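\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,url}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\K}{\mathcal{K}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\title{Control of the two-dimensional Euler equations\\ by an arbitrarily weak localized force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A two-dimensional perfect fluid is exactly controllable from a small region. The known controls overpower the flow, and their amplitude does not decrease when more time is allowed. This leaves open whether the fluid can be controlled when the amplitude is bounded in advance.

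We answer this question on the torus. Every smooth flow can be steered exactly to every other one by a smooth force which is supported in an arbitrary fixed open set and which, together with its curl, is uniformly smaller than an arbitrary $\eps>0$. For flows of size $R$, the time required is of order $R/\eps+1/\sqrt\eps$, and this is optimal. The result extends to flows with bounded vorticity.

The proof adapts the slicing strategy that Piccoli, Rossi and Tr\'elat devised for the kinetic Cucker-Smale model. The vorticity is cut into slices, which are treated in turn, so that its range shrinks a little at every round. Since the actuator cannot move, we first create a uniform wind that carries the slices to it. A weak force can do this because of a rigidity property of the free equations.
\end{abstract}

\section{Introduction}
An actuator can be small in two ways, compared with the flow that it has to manage. It can occupy a small part of the domain, and it can exert a weak force. For perfect fluids, each limitation has been studied separately. This article deals with both at once.

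We study the \textit{controlled Euler equations} on the torus $\T^2=\R^2/\Z^2$,
\begin{equation}\label{euler}
\boxed{\ \partial_t u+(u\cdot\nabla)u+\nabla p=f,\qquad \mathrm{div}\,u=0,\ }
\end{equation}
where $u(t,x)\in\R^2$ is the velocity and $p$ is the pressure. The control is the force $f$. It must vanish outside a fixed nonempty open set $D\subset\T^2$.

\medskip

Localized controls of unrestricted size are well understood. Coron proved the exact controllability of the planar Euler equations by the return method \cite{Cor96}, and Glass treated dimension three \cite{Gl00}. For the periodic setting see \cite{CF} and \cite[Section 5]{KNRT}, and for stabilization see \cite{Cor99,Gl05}. In these works the fluid is flushed through the control region by an auxiliary flow which is faster than the data. For data of size $R$, the controllability proofs take place on the time scale $1/R$ or less and use forces of order $R^2$ or more, however long the available time is. The approximate controllability results with finitely many controls \cite{AS,NR} also rely on large amplitudes.

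Weak forces have been studied by Shnirelman. He connected parallel flows of equal energy and momentum by forces that are small in $L^1_tL^2_x$ \cite{Sh99}, and announced a result for uniformly small forces on the torus \cite{ShAbs}. These forces are not localized, and their curl is not required to be small.

It is natural to ask whether \eqref{euler} is globally controllable by a force that is both localized and subject to a prescribed bound. To our knowledge this was unknown, even for steering the fluid approximately to rest. Two classical arguments suggest a positive answer, but neither applies. In finite dimension, a bracket generating system with recurrent drift is controllable by arbitrarily small controls \cite{Lob,Bon}. However, Euler flows need not be recurrent \cite{Nad}. For semilinear waves, one damps the solution in $D$ until it is small, and then uses local controllability and time reversal \cite{DLZ}. However, a circular vortex whose velocity is supported away from $D$ is a steady solution of \eqref{euler}. It can be arbitrarily strong, and friction in $D$ has no effect on it.

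\medskip

Let us formulate the problem precisely. A \textit{state} is a smooth divergence-free vector field $u$ on $\T^2$. We write $\bar u=\int_{\T^2}u$ for its mean and $\omega=\curl u=\partial_1u_2-\partial_2u_1$ for its vorticity. We write $\Vert\cdot\Vert_q$ for the $L^q$ norm, and we measure states and forces by
$$
\Vert u\Vert_Y=|\bar u|+\Vert\curl u\Vert_\infty,\qquad \Vert f\Vert_F=\Vert f\Vert_\infty+\Vert\curl f\Vert_\infty .
$$

\begin{definition}
Let $\eps>0$. An {\em $\eps$-control} on $[0,T]$ is a force $f\in C_c^\infty((0,T)\times D;\R^2)$ such that
\begin{equation}\label{constraint}
\Vert f(t)\Vert_F\leq\eps\qquad\textrm{for every }t\in[0,T].
\end{equation}
It {\em steers} $u^0$ to $u^1$ if the solution of \eqref{euler} with $u(0)=u^0$ satisfies $u(T)=u^1$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{mainthm}
Let $D\subset\T^2$ be a nonempty open set.
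\begin{itemize}
\item[(i)] There exists $C_D>0$ with the following property. For all $\eps,R>0$, all states $u^0,u^1$ with $\Vert u^0\Vert_Y,\Vert u^1\Vert_Y\leq R$, and every
$$
T\geq C_D\left(\frac R\eps+\frac1{\sqrt\eps}\right),
$$
there exists an $\eps$-control on $[0,T]$ that steers $u^0$ to $u^1$.
\item[(ii)] If $\overline D\neq\T^2$, then there exists $c_D>0$ with the following property. For all $\eps,R>0$, there exists a state $u^0$ with $\Vert u^0\Vert_Y=R$ that no $\eps$-control steers to $0$ in a time less than $c_D(R/\eps+1/\sqrt\eps)$.
\end{itemize}
\end{theorem}

Equivalently, when $\overline D\neq\T^2$, the least amplitude needed to connect all states of size $R$ in time $T$ is comparable to
$$
\frac RT+\frac1{T^2},
$$
for all $R>0$ and $T>0$. No derivative of the vorticity enters this estimate, and therefore the result extends to rough data such as vortex patches.

\begin{corollary}\label{cor_yud}
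Item (i) of Theorem \ref{mainthm} remains true for divergence-free fields $u^0,u^1$ that merely have bounded vorticity. The force is then measurable, is supported in $D$ and satisfies \eqref{constraint} for almost every $t$, and the solution is that of Yudovich.
\end{corollary}

\begin{remark}\label{rem_strategy}
The strategy comes from the work of Piccoli, Rossi and Tr\'elat \cite{PRT} on the kinetic Cucker-Smale equation. They observed that a bounded control acting on a small part of a crowd is enough, because the free dynamics never enlarges the range of the velocities. They cut the crowd into slices and visit the slices in turn, each time pushing the extreme velocities inwards. The gain of one round is small, but it is never lost, and finitely many rounds lead to a region where the problem is easy.

Here the range of the vorticity plays the role of the range of the velocities. The main difference is that the control set of \cite{PRT} moves, whereas $D$ is fixed. If the fluid is close to a uniform wind $b$ of irrational slope, then in the frame of the wind $D$ does move, and it visits every slice. The difficulty is to create and maintain this wind with a weak force, against a strong flow. We do so by decreasing $\Vert u-b\Vert_2$ without enlarging the range of the vorticity. We prove that this process could only stall at a flow that equals $b$ on a disc for a long time, and that such a flow equals $b$ everywhere. In particular, the vortex described above is invisible when we aim at rest, but not when we aim at $b$.
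\end{remark}

\begin{remark}
Several other ingredients are borrowed. Removing pieces of vorticity while they cross the control region is a feature of the return method, see in particular \cite{Gl00}. Uniform translations of the torus are used in \cite{NR}. There $D$ contains two cuts of the torus, so that a uniform force is a localized force plus a gradient; this is not so when $D$ is a small disc. Damping a conserved quantity goes back to Jurdjevic and Quinn \cite{JQ}, and we combine it with compactness and unique continuation as in \cite{DLZ}. Lemma \ref{lem_core} is the nondegeneracy argument for the obstacle problem \cite{Caf}.
\end{remark}

\begin{remark}
The force is not required to be divergence-free. This is necessary, since a divergence-free force supported in a disc cannot change $\bar u$. The constant $C_D$ is not explicit, because one step uses compactness. We do not claim that derivatives of $\curl f$ are small. The proof uses the conservation of momentum, and we leave the case of a domain with walls open.
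\end{remark}

The article is organized as follows. Section \ref{sec_exist} collects standard estimates and introduces a class of controls that are transported by the fluid. Section \ref{sec_free} concerns the equations without control: we show that a flow different from $b$ always offers an opportunity to decrease its distance to $b$. Section \ref{sec_proof} contains the control strategy and the proofs of Theorem \ref{mainthm} and Corollary \ref{cor_yud}.

\section{Existence and uniqueness}\label{sec_exist}
We set $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$, and we denote by $B_\rho$ the open disc of radius $\rho$ centered at $0$.

\subsection{Estimates on the solutions of (\ref{euler})}
Every state satisfies $u=\bar u+\nabla^\perp\Delta^{-1}\omega$. By the Calder\'on-Zygmund and Gagliardo-Nirenberg inequalities, there exists $C_0\geq1$ such that
\begin{equation}\label{norms}
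\begin{gathered}
\Vert u\Vert_2\leq\Vert u\Vert_Y\leq\Vert u\Vert_2+\Vert\omega\Vert_\infty,\qquad \Vert u\Vert_{W^{1,4}}\leq C_0\Vert u\Vert_Y,\\
\Vert u\Vert_\infty\leq C_0\Vert u\Vert_2^{1/3}\Vert u\Vert_Y^{2/3}\leq C_0\Vert u\Vert_Y .
\end{gathered}
\end{equation}

For a smooth force, \eqref{euler} has a unique global smooth solution from every state (see \cite{MB}). We denote by $\Phi_t$ its particle flow, regarded as an area-preserving diffeomorphism of $\R^2$ or of $\T^2$. For every constant vector $b$,
\begin{equation}\label{identities}
\frac{d\bar u}{dt}=\int f,\qquad \partial_t\omega+u\cdot\nabla\omega=\curl f,\qquad \frac{d}{dt}\,\frac12\Vert u-b\Vert_2^2=\int f\cdot(u-b).
\end{equation}
Hence, if $\Vert f\Vert_F\leq\mu$ on $[0,t]$, then
\begin{equation}\label{growth}
\Vert u(t)-b\Vert_2\leq\Vert u(0)-b\Vert_2+\mu t,\qquad \Vert u(t)-b\Vert_Y\leq\Vert u(0)-b\Vert_Y+\mu t .
\end{equation}
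Moreover, if $\Vert u\Vert_Y\leq L$ and $\Vert f\Vert_F\leq L$ on a time interval, then $\Vert\partial_tu\Vert_2\leq L+C_0L^2$. By \eqref{norms}, on this interval,
\begin{equation}\label{holder}
\Vert u(t)-u(s)\Vert_\infty\leq C(L)\,|t-s|^{1/3}.
\end{equation}

The next lemma belongs to the theory of Yudovich \cite{Yud,MB}.

\begin{lemma}\label{lem_compact}
Let $u^k$ be smooth solutions of \eqref{euler} on $[0,T]$ with forces $f^k$, such that $\Vert u^k(t)\Vert_Y$ and $\Vert f^k(t)\Vert_F$ are uniformly bounded. Along a subsequence, $u^k\to u$ uniformly on $[0,T]\times\T^2$, $\omega^k(t)\rightharpoonup\omega(t)$ weakly-$*$ in $L^\infty$ for every $t$, $f^k\rightharpoonup f$ weakly-$*$, and $u$ is the Yudovich solution with initial datum $u(0)$ and force $f$.

If $f^k=0$ for every $k$, then $u$ generates a unique flow of area-preserving homeomorphisms $\Phi_{s,t}$, and $\omega(t)\circ\Phi_{s,t}=\omega(s)$ almost everywhere.
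\end{lemma}

\begin{proof}
By \eqref{norms} and \eqref{holder}, the Arzel\`a-Ascoli theorem applies. Uniform convergence allows us to pass to the limit in \eqref{euler}, and weak solutions with bounded vorticity are unique. The fields $u^k$ are uniformly log-Lipschitz in $x$, so their flows converge uniformly to the flow of $u$. If $f^k=0$, we pass to the limit in $\int\omega^k(t)\phi=\int\omega^k(s)\,\phi\circ\Phi^k_{s,t}$ for continuous $\phi$.
\end{proof}

\subsection{Controls transported by the fluid}
After a translation, we can fix $r\in(0,1/10)$ such that the square $Q=[-3r,3r]^2$ is contained in $D$. For every smooth compactly supported vector field $a$ on $\R^2$, integration by parts gives
\begin{equation}\label{impulse}
\int a=-\int x^\perp\curl a(x)\,dx .
\end{equation}

A source of vorticity in $Q$ can be produced by a force in $Q$. Indeed, fix $\varphi\in C_c^\infty(-3r,3r)$ with integral $1$. Let $g$ be smooth, supported in $Q$ and of zero mean, let $G(x_2)=\int g(s,x_2)\,ds$, and set
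$$
\mathcal Bg(x)=\left(-\varphi(x_1)\int_{-3r}^{x_2}G(s)\,ds,\ \int_{-3r}^{x_1}\big(g(s,x_2)-\varphi(s)G(x_2)\big)\,ds\right).
$$
Then $\mathcal Bg$ is smooth and supported in $Q$. It satisfies $\curl\mathcal Bg=g$ and $\Vert\mathcal Bg\Vert_F\leq C_*\Vert g\Vert_\infty$, where $C_*$ depends only on $r$ and $\varphi$.

We call \textit{slice} a smooth function on $\R^2$ with zero mean, compactly supported in an open disc of radius $2r$. We also regard it as a function on $\T^2$.

\begin{definition}
Let $u^0$ be a state with vorticity $\omega^0$, let $h_1,\ldots,h_n$ be slices, and let $\lambda_1,\ldots,\lambda_n$ be smooth functions of time that vanish at $0$. The associated {\em move} is the divergence-free field $u(t,x)$, with flow $\Phi_t$, such that $u(0)=u^0$ and
\begin{equation}\label{move}
\omega(t)\circ\Phi_t=\omega^0+\sum_{j=1}^n\lambda_j(t)h_j,\qquad \frac{d\bar u}{dt}=-\sum_{j=1}^n\lambda_j'(t)\int_{\R^2}\Phi_t(y)^\perp h_j(y)\,dy .
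\end{equation}
The move is {\em admissible} on $[0,T]$ if $\Phi_t(\supp h_j)\subset B_{3r}$ whenever $t\in[0,T]$ and $\lambda_j'(t)\neq0$.
\end{definition}

\begin{lemma}\label{lem_move}
The system \eqref{move} has a unique global smooth solution, and $\bar u(t)$ depends continuously on the slices in the $C^\infty$ topology (their discs being fixed). If the move is admissible on $[0,T]$, then on this interval it solves \eqref{euler} with
$$
f=\mathcal Bg,\qquad g(t)=\sum_j\lambda_j'(t)\,h_j\circ\Phi_t^{-1},\qquad \Vert f(t)\Vert_F\leq C_*\sum_j|\lambda_j'(t)|\,\Vert h_j\Vert_\infty .
$$
\end{lemma}

\begin{proof}
Set $h_0=\omega^0$, $\lambda_0=1$ and $\xi(t)=\int_0^t\bar u$. The first equation in \eqref{move} says that the functions $H_j(t,x)=h_j\circ\Phi_t^{-1}(x+\xi(t))$ solve
$$
\partial_tH_j+v\cdot\nabla H_j=0,\qquad H_j(0)=h_j,\qquad v=\nabla^\perp\Delta^{-1}\sum_{j=0}^n\lambda_jH_j .
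$$
This system for $H=(H_0,\ldots,H_n)$ does not involve $\bar u$, and it is solved in the same way as the vorticity equation \cite[Chapter 3]{MB}. The energy method gives a local solution. The norm $\Vert H\Vert_\infty$ is constant, and for integers $s\geq3$ we have, on bounded time intervals,
\begin{gather*}
\frac d{dt}\Vert H\Vert_{H^s}\leq C\left(\Vert\nabla v\Vert_\infty+\Vert H\Vert_\infty\right)\Vert H\Vert_{H^s},\\
\Vert\nabla v\Vert_\infty\leq C(1+\Vert H\Vert_\infty)\log(e+\Vert H\Vert_{H^s}).
\end{gather*}
The solution is therefore global and smooth. The $L^2$ estimate for the difference of two solutions, together with interpolation, gives uniqueness and continuous dependence. The flow of $v$ is $\Phi_t-\xi(t)$. Since the slices have zero mean, this flow can replace $\Phi_t$ in the second equation of \eqref{move}, which then determines $\bar u$ by integration.

If the move is admissible, then $g$ is supported in $Q$ and has zero mean. By \eqref{move} and \eqref{impulse}, $\partial_t\omega+u\cdot\nabla\omega=\curl f$ and $d\bar u/dt=\int f$. The field $\partial_tu+(u\cdot\nabla)u-f$ thus has zero curl and zero mean, so it is a gradient.
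\end{proof}

\section{The Euler flow without control}\label{sec_free}
From now on, $b$ is a fixed unit vector with irrational slope. The half-line $\{-tb\mid t\geq0\}$ is dense in $\T^2$. Hence there exist $t_1,\ldots,t_n\geq0$ such that the discs $B_r-t_jb$ cover $\T^2$. By symmetry, so do the discs $B_r+t_jb$. We set
$$
T_*=1+\max_jt_j,\qquad c_0=\left(\frac{r}{40\,C_0}\right)^3 ,
$$
and, for $A>0$, we introduce the set of states
$$
\K(A)=\left\{u\ \mid\ \Vert\omega\Vert_\infty\leq A,\ \ \Vert u-b\Vert_2\leq c_0A\right\}.
$$
It is invariant under \eqref{euler} with $f=0$. By \eqref{norms}, every $u\in\K(A)$ satisfies
\begin{equation}\label{inK}
\Vert u-b\Vert_Y\leq2A,\qquad \Vert u-b\Vert_\infty\leq2C_0c_0^{1/3}A=\frac{rA}{20}.
\end{equation}

We denote by $\psi$ the stream function of $u-b$ on $\R^2$, defined by $\nabla^\perp\psi=u-b$ and $\psi(0)=0$. Thus $\Delta\psi=\omega$. For a force supported in $Q$, the last identity in \eqref{identities} becomes
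\begin{equation}\label{energy}
\frac d{dt}\,\frac12\Vert u-b\Vert_2^2=-\int\psi\,\curl f .
\end{equation}
To approach $b$, we should therefore add vorticity where $\psi$ is large and remove it where $\psi$ is small. The next proposition says that, after a bounded waiting time, this can always be done without leaving the range $[-A,A]$.

\begin{proposition}\label{prop_gain}
For all $A,\delta>0$ there exists $\gamma>0$ with the following property. Let $u$ solve \eqref{euler} with $f=0$, $u(0)\in\K(A)$ and $\Vert u(0)-b\Vert_2\geq\delta$. Then there exist $t\in[0,T_*]$ and $h\in C_c^\infty(B_{2r})$ such that
\begin{equation}\label{gain}
\int h=0,\qquad \Vert\omega(t)+h\Vert_\infty\leq A,\qquad \int h\,\psi(t)>\gamma .
\end{equation}
\end{proposition}

We first prove two lemmas. The first one shows that a flow which equals $b$ on a disc leaves a uniform wake behind that disc.

\begin{lemma}\label{lem_wake}
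Let $u$ be a limit of solutions without force on $[0,T_*]$, as in Lemma \ref{lem_compact}. If $u(t)=b$ on $B_r$ for every $t\in[0,T_*]$, then $u(T_*)=b$ on $\T^2$.
\end{lemma}

\begin{proof}
Let $O$ be an open disc of radius $r$, and assume that $u(t)=b$ on $O$ for every $t\in[s,T_*]$. Take $s\leq t'\leq t\leq T_*$ with $t-t'\leq r/2$, and set $O_t=\Phi_{t',t}(O)$. This is a connected open set.

Since $\omega(t')=0$ on $O$, we have $\omega(t)=0$ on $O_t$. The field $u(t)$ is thus free of curl and divergence on $O_t$. It is harmonic there, hence real analytic. The particle that starts from the center of $O$ at time $t'$ moves with velocity $b$ and is still in $O$ at time $t$. Hence $O_t\cap O$ is a nonempty open set on which $u(t)=b$, and by analyticity $u(t)=b$ on $O_t$.

This holds for every such $t$. All the particles issued from $O$ therefore move with velocity $b$, and $O_t=O+(t-t')b$. We have shown that $u(t)=b$ on $O+\tau b$ for all $\tau\in[0,r/2]$ and $t\in[s+\tau,T_*]$.

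By induction, starting from $O=B_r$ and $s=0$, we get $u(t)=b$ on $B_r+\tau b$ whenever $0\leq\tau\leq t\leq T_*$. The discs $B_r+t_jb$ cover $\T^2$, and the lemma follows.
\end{proof}

The second lemma shows that the bound on the vorticity cannot be saturated on a whole superlevel set of $\psi$ that reaches $B_r$.

\begin{lemma}\label{lem_core}
Let $\psi\in C^1(B_{2r})$ have oscillation less than $Ar^2/4$, and let $s\in\R$. If $\Delta\psi=A$ in the sense of distributions on $\{x\in B_{2r}\mid\psi(x)>s\}$, then $\psi\leq s$ on $B_r$.
\end{lemma}

\begin{proof}
Assume that $\psi(x_0)>s$ for some $x_0\in B_r$. The function $w=\psi-A|x-x_0|^2/4$ is harmonic on $O=\{x\in x_0+B_r\mid\psi(x)>s\}$ and continuous on $\overline O$. At a point of $\partial O$, either $\psi=s$ or $|x-x_0|=r$. In both cases $w<\psi(x_0)=w(x_0)$, which contradicts the maximum principle.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_gain}.]
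Assume the contrary. Then, for every $k\geq1$, there is a solution $u^k$ as in the statement such that $\int h\,\psi^k(t)\leq1/k$ for every $t\in[0,T_*]$ and every $h\in C_c^\infty(B_{2r})$ that satisfies the first two conditions in \eqref{gain}. Let $u$ be a limit given by Lemma \ref{lem_compact}. For every $t$, we have $\Vert\omega(t)\Vert_\infty\leq A$ and $\Vert u(t)-b\Vert_2\geq\delta$, and $\psi^k(t)\to\psi(t)$ uniformly on $B_{2r}$. By \eqref{inK}, the oscillation of $\psi(t)$ on $B_{2r}$ is at most $4r\cdot rA/20<Ar^2/4$.

We fix $t$ and omit it from the notation. Given $\phi_+,\phi_-\in C_c^\infty(B_{2r};[0,1])$, set
$$
M^k_\pm=\int\phi_\pm\,(A\mp\omega^k)\in[0,2A],\qquad h^k=\frac{M^k_-\,\phi_+(A-\omega^k)-M_+^k\,\phi_-(A+\omega^k)}{4A}.
$$
The function $h^k$ has zero mean. Moreover $\omega^k+h^k$ is at each point a convex combination of $\omega^k$, $A$ and $-A$, so it takes its values in $[-A,A]$. Hence $\int h^k\psi^k\leq1/k$, and in the limit
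\begin{equation}\label{stall}
\iint\phi_+(x)\phi_-(y)\,(A-\omega(x))\,(A+\omega(y))\,(\psi(x)-\psi(y))\,dx\,dy\leq0 .
\end{equation}
Let $s\in\R$. We claim that
$$
\omega=A\ \textrm{ a.e. on }B_{2r}\cap\{\psi>s\}\qquad\textrm{or}\qquad\omega=-A\ \textrm{ a.e. on }B_{2r}\cap\{\psi<s\}.
$$
Otherwise, we could choose $\phi_+$ supported in the first set and $\phi_-$ supported in the second, with $\int\phi_\pm(A\mp\omega)>0$. The integral in \eqref{stall} would then be positive.

By Lemma \ref{lem_core}, applied to $\psi$ or to $-\psi$, we have either $\psi\leq s$ on $B_r$ or $\psi\geq s$ on $B_r$. Since $s$ is arbitrary, $\psi$ is constant on $B_r$. Thus $u(t)=b$ on $B_r$ for every $t\in[0,T_*]$. Lemma \ref{lem_wake} gives $u(T_*)=b$, which contradicts $\Vert u(T_*)-b\Vert_2\geq\delta$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec_proof}
By scaling and time reversal, item (i) will follow from the next statement.

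\begin{proposition}\label{prop_wind}
There exists $C>0$, depending only on $D$ and $b$, such that for every $\eps\in(0,1]$, every state with $\Vert u^0\Vert_Y\leq1$ can be steered to $b$ by an $\eps$-control in time at most $C/\eps$.
\end{proposition}

We use two operations. \textit{Damping} (Section \ref{sec_damp}) brings the velocity close to $b$ and does not enlarge the range of the vorticity. \textit{Sweeping} (Section \ref{sec_sweep}) shrinks this range, provided that the velocity is close to $b$. The fundamental step of Section \ref{sec_step} combines them, and the complete strategy of Section \ref{sec_complete} iterates that step.

We fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,+\infty)$, with $\chi'\leq4$. The force of each operation vanishes near both ends of its time interval, so that a concatenation of operations gives a smooth force.

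\subsection{Damping}\label{sec_damp}

\begin{lemma}\label{lem_damp}
For all $A,\delta>0$ there exists $C(A,\delta)$ such that, for every $\eps\in(0,1]$, every state of $\K(A)$ can be steered by an $\eps$-control, in time at most $C(A,\delta)/\eps$, to a state $u\in\K(A)$ with $\Vert u-b\Vert_2\leq\delta$.
\end{lemma}

\begin{proof}
Assume that the current state belongs to $\K(A)$ and satisfies $\Vert u-b\Vert_2>\delta$. We let it evolve freely until the time given by Proposition \ref{prop_gain}, which we take as the new origin of time. The function $h$ of \eqref{gain} is a slice, and $\Vert h\Vert_\infty\leq2A$. We perform on $[0,\tau]$ the move with this single slice and with
$$
\lambda(t)=\theta\,\chi(t/\tau),\qquad \theta=\eps\min\left(1,\frac\tau{8C_*A}\right),
$$
where $\tau\in(0,1]$ will depend only on $A$ and $\delta$.

As long as the move is admissible, Lemma \ref{lem_move} gives $\Vert f\Vert_F\leq\eps$, and then $\Vert u(t)-b\Vert_Y\leq2A+1$ by \eqref{growth} and \eqref{inK}. By \eqref{norms} and \eqref{holder}, there exists $M=M(A)$ such that
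$$
\Vert u(t)\Vert_\infty\leq M,\qquad\Vert u(t)-u(0)\Vert_\infty\leq Mt^{1/3}.
$$
We require $M\tau\leq r/2$. By continuity, the particles issued from $B_{2r}$ then stay in $B_{5r/2}$, and the move is admissible on $[0,\tau]$. For $y\in B_{2r}$ and $t\leq\tau$,
\begin{align*}
|\psi(t,\Phi_t(y))-\psi(0,y)|&\leq|\psi(t,\Phi_t(y))-\psi(t,y)|+|\psi(t,y)-\psi(0,y)|\\
&\leq(M+1)M\tau+M\tau^{1/3}.
\end{align*}
We choose $\tau$ so small that the right-hand side is at most $\gamma/(4A)$. Then \eqref{energy} and \eqref{gain} give
$$
\frac d{dt}\Vert u-b\Vert_2^2=-2\lambda'(t)\int h(y)\,\psi(t,\Phi_t(y))\,dy\leq-\gamma\,\lambda'(t).
$$
The move thus decreases $\Vert u-b\Vert_2^2$ by at least $\gamma\theta$. Moreover, $\omega(\tau)\circ\Phi_\tau=(1-\theta)\omega(0)+\theta(\omega(0)+h)$ takes its values in $[-A,A]$. Hence $u(\tau)\in\K(A)$.

We repeat this round while $\Vert u-b\Vert_2>\delta$. Each round lasts at most $T_*+1$, and there are at most $c_0^2A^2/(\gamma\theta)$ rounds. Since $\theta/\eps$ and $\gamma$ depend only on $A$ and $\delta$, the lemma follows.
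\end{proof}

\subsection{Sweeping}\label{sec_sweep}
Let $(\zeta_j)_{1\leq j\leq n}$ be a smooth partition of unity on $\T^2$, with $\zeta_j$ compactly supported in $B_r-t_jb$. Let $u^0$ be a state, let $\theta\in(0,1]$ and let $q\in\R^2$. The \textit{sweep} with parameters $(\theta,q)$ is the move on $[0,T_*]$ defined by
$$
h_j=\curl\big(\zeta_j\,(u^0-b-q)\big),\qquad\lambda_j(t)=-\theta\,\chi\left(\frac{t-t_j}r\right),
$$
where $h_j$ is regarded as a function supported in the disc $B_r-t_jb$ of $\R^2$. Thus a fraction $\theta$ of the $j$-th slice is removed at the time when the wind carries it across $D$. The vector $q$ will serve only once, to adjust the final mean velocity.

\begin{lemma}\label{lem_sweep}
There exist $C_1,C_2\geq1$ and $\sigma>0$, depending only on $D$ and $b$, with the following property. Set $N=\Vert u^0-b\Vert_Y+|q|$, and assume that
\begin{equation}\label{small}
\left(\Vert u^0-b\Vert_2+C_1\theta N\right)\left(\Vert u^0-b\Vert_Y+C_1\theta N\right)^2\leq\sigma .
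\end{equation}
Then the sweep is admissible, its force satisfies $\Vert f\Vert_F\leq C_1\theta N$, and the final state $u^+=u(T_*)$ satisfies
\begin{gather}
\Vert\omega^+\Vert_\infty=(1-\theta)\Vert\omega^0\Vert_\infty,\qquad\Vert u^+-b\Vert_2\leq\Vert u^0-b\Vert_2+C_1\theta N,\label{sweep1}\\
\left|\bar u^+-b-(1-\theta)(\bar u^0-b)-\theta q\right|\leq C_2\,\theta N^2 .\label{sweep2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{norms}, $\Vert h_j\Vert_\infty\leq(1+C_0\Vert\nabla\zeta_j\Vert_\infty)N$. We can therefore choose $C_1$ such that
$$
C_*\sum_j|\lambda_j'(t)|\,\Vert h_j\Vert_\infty\leq C_1\theta N/T_* .
$$
We define $\sigma$ by $C_0\sigma^{1/3}T_*=r/2$.

Write $\Phi_t(y)=y+tb+e(t,y)$. If $y\in\supp h_j$ and $\lambda_j'(t)\neq0$, then $y+tb\in B_{2r}$. Hence the move is admissible as long as $\Vert e(t)\Vert_\infty<r$. During this time, Lemma \ref{lem_move} and \eqref{growth} give
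\begin{equation}\label{during}
\Vert u(t)-b\Vert_2\leq\Vert u^0-b\Vert_2+C_1\theta N,\qquad\Vert u(t)-b\Vert_Y\leq\Vert u^0-b\Vert_Y+C_1\theta N .
\end{equation}
By \eqref{norms} and \eqref{small}, it follows that $\Vert u(t)-b\Vert_\infty\leq C_0\sigma^{1/3}$, and thus $\Vert e(t)\Vert_\infty\leq r/2$. By continuity, the move is admissible on the whole of $[0,T_*]$, and \eqref{during} holds there.

Since $\sum_jh_j=\omega^0$ on $\T^2$ and $\lambda_j(T_*)=-\theta$, we have $\omega^+\circ\Phi_{T_*}=(1-\theta)\omega^0$. This proves \eqref{sweep1}.

Finally, since $h_j$ has zero mean, \eqref{impulse} gives
$$
-\int\Phi_t(y)^\perp h_j(y)\,dy=\int\zeta_j\,(u^0-b-q)-\int e(t,y)^\perp h_j(y)\,dy .
$$
We insert this in \eqref{move} and integrate in time. The first term contributes $-\theta(\bar u^0-b-q)$ to $\bar u^+-\bar u^0$. By \eqref{norms} and \eqref{during}, $\Vert e(t)\Vert_\infty\leq T_*C_0(1+C_1)N$, so the second term contributes at most $C_2\theta N^2$ for a suitable $C_2$. This proves \eqref{sweep2}.
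\end{proof}

\subsection{Fundamental step}\label{sec_step}
A sweep reduces the vorticity, but it may increase the distance to $b$, and hence weaken the wind on which it relies. For this reason we remove only a small fixed fraction of the vorticity before damping again. We set
$$
A_0=\frac2{c_0},\qquad\delta_0=\min\left(\frac{c_0}4,\frac\sigma{18A_0^3}\right),\qquad\theta_0=\frac{\delta_0}{2C_1}.
$$

\paragraph{Definition of the fundamental step.}
Let $A\in(0,A_0]$ and $\eps\in(0,1]$. Starting from a state of $\K(A)$, we first apply Lemma \ref{lem_damp} with $\delta=\delta_0A$. We then perform $k=\lceil A_0/\eps\rceil$ successive sweeps with $\theta=\theta_0/k$ and $q=0$, each built from the current state.

\begin{lemma}\label{lem_step}
The fundamental step defines an $\eps$-control. It steers every state of $\K(A)$ into $\K(e^{-\theta_0}A)$ in time at most $C(A)/\eps$, where $C(A)$ depends neither on the state nor on $\eps$.
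\end{lemma}

\begin{proof}
We prove by induction on $i\in\{0,\ldots,k\}$ that, after $i$ sweeps,
\begin{equation}\label{induction}
\Vert\omega\Vert_\infty\leq(1-\theta)^iA,\qquad\Vert u-b\Vert_2\leq\left(1+\frac ik\right)\delta_0A .
\end{equation}
For $i=0$ this is Lemma \ref{lem_damp}. Assume \eqref{induction} for some $i<k$. Then $N=\Vert u-b\Vert_Y\leq2A$, and hence $C_1\theta N\leq\delta_0A/k\leq\eps$. The left-hand side of \eqref{small} is at most $2\delta_0A\,(3A)^2\leq\sigma$. Lemma \ref{lem_sweep} therefore applies. The force satisfies \eqref{constraint}, and \eqref{sweep1} gives \eqref{induction} for $i+1$.

For $i=k$ we obtain $\Vert\omega\Vert_\infty\leq e^{-\theta_0}A$ and $\Vert u-b\Vert_2\leq c_0A/2\leq c_0e^{-\theta_0}A$, because $\theta_0\leq1/8$. The duration of the step is at most $C(A,\delta_0A)/\eps+kT_*$.
\end{proof}

\subsection{Complete strategy}\label{sec_complete}
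We fix $\eta>0$ such that
\begin{equation}\label{eta}
(1+2C_1)^3\eta^3\leq\sigma,\qquad8C_2\eta\leq1 .
\end{equation}
The complete strategy repeats the fundamental step until $\Vert u-b\Vert_Y\leq\eta$. In that region the wind maintains itself, and sweeps alone are enough.

\begin{lemma}\label{lem_final}
For every $\eps\in(0,1]$, every state with $\Vert u-b\Vert_Y\leq\eta$ can be steered to $b$ by an $\eps$-control in time at most $(4C_1\eta/\eps+1)T_*$.
\end{lemma}

\begin{proof}
Let $\rho=\Vert u-b\Vert_Y\leq\eta$, let $\theta\in(0,1]$ and let $|q|\leq\rho$. Then $N\leq2\rho$. By \eqref{eta}, the condition \eqref{small} holds and the right-hand side of \eqref{sweep2} is at most $\theta\rho/2$. The force of the sweep is bounded by $2C_1\theta\rho$.

If $2C_1\rho>\eps$, we sweep with $q=0$ and $\theta=\eps/(2C_1\rho)$. The force satisfies \eqref{constraint}, and \eqref{sweep1} and \eqref{sweep2} give
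$$
\Vert u^+-b\Vert_Y\leq(1-\theta)\rho+\frac{\theta\rho}2=\rho-\frac\eps{4C_1}.
$$
After at most $4C_1\eta/\eps$ such sweeps, we have $2C_1\rho\leq\eps$.

We then perform a last sweep, with $\theta=1$. For every $|q|\leq\rho$ its force satisfies \eqref{constraint}, and it removes all the vorticity. The final state is thus a constant field $b+q+E(q)$, where $|E(q)|\leq\rho/2$ by \eqref{sweep2}. The map $E$ is continuous by Lemma \ref{lem_move}. By Brouwer's theorem, $-E$ has a fixed point $q$ in the closed disc of radius $\rho$. For this $q$, the final state is $b$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_wind}.]
If $\Vert u^0\Vert_Y\leq1$, then $\Vert\omega^0\Vert_\infty\leq1\leq A_0$ and $\Vert u^0-b\Vert_2\leq2=c_0A_0$. Hence $u^0\in\K(A_0)$. Set $A_i=e^{-i\theta_0}A_0$, and let $I$ be the first integer such that $2A_I\leq\eta$. The numbers $I$ and $A_0,\ldots,A_I$ depend neither on $u^0$ nor on $\eps$. By Lemma \ref{lem_step}, $I$ fundamental steps steer $u^0$ into $\K(A_I)$ in time at most $\sum_{i<I}C(A_i)/\eps$. By \eqref{inK}, the state reached satisfies $\Vert u-b\Vert_Y\leq\eta$, and Lemma \ref{lem_final} concludes the proof.
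\end{proof}

\subsection{End of the proof of Theorem \ref{mainthm}}
\paragraph{Proof of (i).}
Assume first that $R\leq1$ and $\eps\leq1$. By Proposition \ref{prop_wind}, an $\eps$-control steers $u^0$ to $b$. By the same proposition, applied with $-b$ in place of $b$, an $\eps$-control $f$ steers $-u^1$ to $-b$ along a solution $u$, in some time $T'$. The field $-u(T'-t)$ solves \eqref{euler} with the force $f(T'-t)$, and it goes from $b$ to $u^1$. Since $b$ is a steady state, we can wait there as long as we wish. Hence there exists $C_D$ such that $u^0$ can be steered to $u^1$ in any time $T\geq C_D/\eps$.

In general, set $\Lambda=\max(R,\sqrt\eps)$. By the previous case, an $\eps/\Lambda^2$-control $f$ steers $u^0/\Lambda$ to $u^1/\Lambda$, along a solution $u$, in any time greater than or equal to $C_D\Lambda^2/\eps$. The field $\Lambda u(\Lambda t)$ solves \eqref{euler} with the force $\Lambda^2f(\Lambda t)$, which is an $\eps$-control. It goes from $u^0$ to $u^1$ in any time greater than or equal to $C_D\Lambda/\eps$. It remains to note that $\Lambda/\eps\leq R/\eps+1/\sqrt\eps$.

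\paragraph{Proof of (ii).}
Fix a point $x_0$ at distance $d>0$ from $\overline D$. Choose a state with $\bar u^0=0$ and $\omega^0(x_0)=\Vert\omega^0\Vert_\infty=R$, and assume that an $\eps$-control steers it to $0$ in time $T$. The vorticity of the particle issued from $x_0$ goes from $R$ to $0$ at a rate at most $\eps$, so that $T\geq R/\eps$. This vorticity is constant outside $D$, so the particle must reach $D$. By \eqref{norms} and \eqref{growth} (with $b=0$), its speed is at most $C_0(R+\eps T)\leq2C_0\eps T$. Hence $d\leq2C_0\eps T^2$. The two lower bounds on $T$ give (ii) with $c_D=\frac12\min\big(1,\sqrt{d/(2C_0)}\big)$. \qed

\subsection{Proof of Corollary \ref{cor_yud}}
Mollification gives states $u^{0,k}$ and $u^{1,k}$ that converge uniformly to $u^0$ and $u^1$, with $\Vert u^{0,k}\Vert_Y,\Vert u^{1,k}\Vert_Y\leq R$. Theorem \ref{mainthm} provides $\eps$-controls $f^k$ that steer $u^{0,k}$ to $u^{1,k}$ in the same time $T$. By construction they are all supported in $Q$. By \eqref{growth}, the corresponding solutions satisfy $\Vert u^k(t)\Vert_Y\leq R+\eps T$. Lemma \ref{lem_compact} yields a Yudovich solution with $u(0)=u^0$ and $u(T)=u^1$, whose force is a weak-$*$ limit of the $f^k$. The support condition and the bound \eqref{constraint}, for almost every $t$, pass to this limit. \qed

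\end{document}
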